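\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\fI}{\mathfrak{I}}
\newcommand{\fK}{\mathfrak{K}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\bW}{\mathbf{W}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\bP}{\mathbf{\Pi}}
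\newcommand{\Id}{\mathbf{Id}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\p}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\f}{\varphi}
\newcommand{\Sap}{\Sigma_{\mathrm{ap}}}
\newcommand{\mfl}{\mu_{\mathrm{fl}}}
\newcommand{\ress}{r_{\mathrm{ess}}}
\newcommand{\der}[1]{(#1\cdot\nabla)}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\inter}{int}

\begin{document}

\title[Instability of magnetized flows]{Universal shortwave instability of magnetized ideal flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that an arbitrarily weak magnetic field makes a steady ideal
flow exponentially unstable, at a rate independent of the field
strength, unless the flow belongs to an explicit list. On the torus
the list consists of the flows with constant pressure. In a container
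it consists of circular flows whose angular speed does not decrease
outward. No symmetry, nondegeneracy or stretching is assumed. We also
find the essential spectral radius of the linearized equations of
magnetohydrodynamics on the torus when the field is aperiodic. For
field-aligned steady states we prove the spectral mapping theorem off
the unit circle, and show that aperiodic non-helical flows are
unstable at every super-Alfv\'en speed.
\end{abstract}

\keywords{essential spectrum, ideal magnetohydrodynamics, shortwave
perturbations, magnetorotational instability, linear cocycle, crossed
product}

\maketitle

\tableofcontents

\section{Introduction}

The most widely applicable test for instability of an ideal fluid is
due to Friedlander and Vishik \cite{FV91} and to Lifschitz and Hameiri
\cite{LH}. One inserts a wave packet $b\,e^{iS/\delta}$,
$\delta\ll1$, into the Euler equation linearized at a steady flow $u$.
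To leading order the position, the frequency $\xi=\nabla S$ and the
amplitude $b\perp\xi$ of the packet obey
\begin{equation}\label{BAS}
 \dot x=u(x),\qquad \dot\xi=-\p u^{\top}\xi,\qquad P\dot b+Qb=0 .
\end{equation}
Here and below
\[
 n=\xi/|\xi|,\qquad P=\id-n\otimes n,\qquad Q=P\,\p u\,P .
\]
Vishik \cite{V96} proved that on the torus the essential spectral
radius of the linearized group is $e^{\mu t}$, where $\mu$ is the
maximal growth rate of $b$. Shvydkoy \cite{Shv} extended this formula
to a general class of advective equations and described their
essential spectra in Sobolev spaces.

Two questions stand behind this theory. The first is which flows are
exponentially unstable. Exponential stretching of trajectories is
sufficient, and so are certain resonances on closed streamlines, but
such conditions have to be checked flow by flow. The second is whether
growth of the energy is detected by the spectrum of the generator. In
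\cite{Shv} this is proved for Sobolev norms of large index, provided
the flow stretches exponentially, and the energy norm is left open;
see also \cite{LV,Shv10}.

We study both questions for a perfectly conducting fluid that carries
a magnetic field $B$. It has been known since Velikhov \cite{Vel} and
Chandrasekhar \cite{Ch60} that the limit $B\to0$ is singular. A
circular flow whose angular speed decreases outward is destabilized by
any weak axial field, and Balbus and Hawley \cite{BH} recognized the
importance of this magnetorotational instability for accretion discs.
For further analysis of circular flows see \cite{KPS,KSF}. Lebovitz
and Zweibel \cite{LZ} found instabilities of linear flows with
elliptic streamlines. Parametric resonance of Alfv\'en waves in a
helical flow was observed numerically in \cite{RMBM}, and unstable
continua of axisymmetric plasmas with flow were studied in
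\cite{GBHK}. For general steady states, Friedlander and Vishik
\cite{FV95,VF98} bounded the growth rate from below by that of a local
hyperbolic system, a relative of the ballooning equations
\cite{Ham,HL}. We know of no earlier proof that this bound is exact,
or that it is positive for flows of arbitrary geometry.

Our main result settles the first question for weak fields. Let $M$ be
the torus $\T^3$ or a {\bf container}, by which we mean the closure of
a bounded smooth domain in $\R^3$. A vector field is {\bf admissible}
if it is smooth, divergence-free and tangent to $\p M$. In a field of
size $\e$, packets of wavelength $\e$ have two amplitudes
$z_\pm\perp\xi$, and the last equation in \eqref{BAS} becomes
\begin{equation}\label{weak}
 P\dot z_\pm\mp ikz_\pm+Qz_\mp=0 .
\end{equation}
The Alfv\'en frequency $k$ is constant in time. It can be given any
real value by adjusting the wavelength. Let $\mu_*\ge0$ be the maximal
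growth rate of \eqref{weak} over all trajectories and all $k\in\R$
(see \eqref{mustar}). This number depends on $u$ alone.

\begin{theorem}\label{T:main}
Let $u$ be an admissible steady Euler flow in $M$, and let $B_0$ be an
admissible field that does not vanish identically on any open set. Let
$\bG^\e_t$ be the evolution operator in $L^2$ of ideal
magnetohydrodynamics, linearized at the solution with initial data
$(u,\e B_0)$.
\begin{itemize}
\item[1)] For every $t\ge0$ one has
$\liminf_{\e\to0}\|\bG_t^\e\|\ge e^{\mu_*t}$.
\item[2)] On $\T^3$, $\mu_*=0$ if and only if the pressure of $u$ is
constant.
\item[3)] In a container, $\mu_*=0$ if and only if each component of
$\{x\in\inter M:u(x)\ne0\}$ is a domain of revolution in which
\[
 u=r\Omega\,e_\vartheta,\qquad
 \p_\vartheta\Omega=\p_z\Omega=0,\qquad \p_r\Omega^2\ge0,
\]
in cylindrical coordinates about its axis.
\end{itemize}
\end{theorem}

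Thus on the torus a single curved streamline forces exponential
instability. In a container, the only flows that escape are the
circular ones allowed by the criterion of Velikhov and Chandrasekhar.
If no open piece of the wall is a surface of revolution, then every
nonzero steady flow is unstable (Corollary \ref{C:wall}).

The background in Theorem \ref{T:main} depends on time, and the limit
$\e\to0$ is taken first. Our other results concern exact steady states
with a field of fixed strength. Perturbations are then carried by the
two velocities $u\pm B$, so the equations lie outside the class of
\cite{Shv}. Where $B\cdot\xi=0$ the amplitudes obey the hyperbolic
system \eqref{line} along field lines. Let $\mfl$ be its growth rate.

\begin{theorem}\label{T:radius}
Let $\bG_t$ be the group obtained by linearization at a smooth steady
state $(u,B)$ on $\T^3$. Then $\ress(\bG_t)\le e^{\mfl t}$ for
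$t\ge0$. If the non-closed lines of $B$ are dense and the zeros of $B$
are nondegenerate, then
\[
 \ress(\bG_t)=e^{\mfl t}.
\]
\end{theorem}

The same method gives the exact value of $\lim\|\bG^\e_t\|$ on the
torus (Theorem \ref{T:limit}).

Every steady Euler flow $u$ produces the field-aligned steady states
$(u,cu)$, $c\in\R$. They are super-Alfv\'en if $|c|<1$. For $|c|=1$
there is no exponential growth, as Chandrasekhar \cite{Ch56} observed.
The effect of this threshold on stability was asked about recently in
\cite{LM}. We call $u$ {\bf helical} if each of its streamlines in
$\inter M$ is a point, a straight line, a circle or a circular helix.

\begin{theorem}\label{T:aligned}
Let $u$ be an admissible steady Euler flow in $M$, and let
$\bG_t=e^{t\bL}$, $t>0$, be obtained by linearization at $(u,cu)$. If
$u$ is not helical, there are $\gamma,c_0>0$ depending only on $u$
such that
\begin{itemize}
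\item[1)] $\ress(\bG_t)\ge e^{\gamma t}$ for $0<|c|<c_0$;
\item[2)] $\ress(\bG_t)\ge e^{(1-|c|)\gamma t}$ for all $0<|c|<1$,
provided the non-closed streamlines are dense.
\end{itemize}
Whether or not $u$ is helical,
\begin{itemize}
\item[3)] $\ress(\bG_t)\le1$ for $|c|\ge1$, provided $M=\T^3$ and
$\curl u=\alpha u$ for some function $\alpha$;
\item[4)] for $c\ne0,\pm1$ the sets $\sigma(\bG_t)$ and
$e^{t\sigma(\bL)}$ coincide off the unit circle.
\end{itemize}
\end{theorem}

By 3), the range of $c$ in 2) cannot be enlarged in general. Part 4)
answers the second question for aligned states, and shows that in 1)
and 2) the generator has spectrum in the open right half-plane. All
our results are linear, and they do not classify the flows with
$\mu=0$ in the absence of a field.

Sections \ref{S:form} and \ref{S:ampl} set up the amplitude systems,
and Section \ref{S:radius} contains the proof of Theorem
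\ref{T:radius}. The source of instability is explained in Section
\ref{S:general}. We continue \eqref{weak} to imaginary $k$ and deduce
from the maximum principle that $\mu_*>0$ whenever $\tr Q^2$ has
positive mean for some invariant measure. This way of using a spectral
parameter goes back to Herman \cite{Her} and Kotani \cite{Kot}, and
its prototype is Borg's theorem \cite{Borg} that a nonconstant
periodic potential opens a gap. It applies to every flow for the
following reason. The matrix $Q$ is symmetric when $\xi$ is orthogonal
to the vorticity, and this orthogonality is preserved in time. So if
$\mu_*=0$, every particle carries a material plane that moves without
strain. In Section \ref{S:rigid} we determine the flows with this
property. Section \ref{S:aligned} treats aligned fields, which are
reduced to \eqref{weak} by a Lorentz transformation.

\section{Formulation}\label{S:form}

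\subsection{The equations}
In the Els\"asser variables $Z_\pm=u\pm B$ the equations of ideal
incompressible magnetohydrodynamics read
\begin{equation}\label{mhd}
 \p_tZ_\pm+\der{Z_\mp}Z_\pm+\nabla p=0 ,
\end{equation}
where $u$ and $B$ are real admissible fields. They are locally well
posed in Sobolev spaces of large index \cite{Sec}. In particular, in
the setting of Theorem \ref{T:main} the solution $(u^\e,B^\e)$ exists
on any given interval $[0,t]$ for small $\e$, and tends to $(u,0)$ in
$C^\infty$ there.

Let $H$ be the closure of the complex admissible fields in $L^2$, and
let $\bP$ be the orthogonal projection onto $H$. The linearization of
\eqref{mhd} at a smooth solution is
\begin{equation}\label{lin}
 \p_tf_\pm+\bP\bigl[\der{Z_\mp}f_\pm+\p Z_\pm f_\mp\bigr]=0 .
\end{equation}
We write $\bG_t$ for its evolution operator from time $0$ to time $t$
on the energy space $H\oplus H$.

The Lie bracket of admissible fields is admissible. Hence for
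admissible $Z,f$ and a smooth function $q$,
\begin{equation}\label{comm}
\begin{aligned}
 (\Id-\bP)\der{Z}f&=(\Id-\bP)\,\p Z f,\\
 \bP\der{Z}\nabla q&=-\bP\,\p Z^\top\nabla q .
\end{aligned}
\end{equation}
So the commutator $[Z\cdot\nabla,\bP]$ is bounded on $L^2$ by
$2\|\p Z\|_\infty$. On $H$ the operator $\bP\der{Z}$ is a bounded
perturbation of the Lie derivative. For real $Z$ it is therefore
skew-adjoint, with the admissible fields as a core. Consequently the
norm of a solution of \eqref{lin} grows at a rate at most
$\max_\pm\|\p Z_\pm\|_\infty$.

\subsection{Essential spectrum}
As in \cite{Shv}, the essential spectrum of a bounded operator $\bT$
is obtained by removing from $\sigma(\bT)$ the isolated eigenvalues of
finite algebraic multiplicity. Let $\|\bT\|_\cC$ be the distance from
$\bT$ to the compact operators. Nussbaum's formula \cite{Nus} states
that
\begin{equation}\label{nuss}
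 \ress(\bT)=\lim_{j\to\infty}\|\bT^j\|_\cC^{1/j}.
\end{equation}
If $f_j$ are unit vectors tending weakly to zero, then
$\limsup\|\bT f_j\|\le\|\bT\|_\cC$.

\section{The amplitude systems}\label{S:ampl}

\subsection{Derivation}

\begin{lemma}\label{L:wkb}
Let $(u,B)$ be a smooth solution on $[0,T]$, and let $a=(a_+,a_-)$ be
smooth with compact support in $[0,T]\times\inter M$. Let $S$ be a
smooth real function near this support, with
\[
 \p_tS+u\cdot\nabla S=0,\qquad \xi=\nabla S\ne0,\qquad a_\pm\perp\xi .
\]
For $0<\delta<1$ put $k=\delta^{-1}B\cdot\xi$ and
\[
 r_\pm=P\bigl[(\p_t+Z_\mp\cdot\nabla)a_\pm\mp ika_\pm
 +\p Z_\pm a_\mp\bigr].
\]
Then there is a pair of admissible fields
$F=ae^{iS/\delta}+O(\delta)$ such that
\[
 \|\bG_tF(0)-F(t)\|\le C\bigl(\delta+\max_{[0,T]}\|r\|\bigr),
 \qquad 0\le t\le T .
\]
The constants are uniform as long as $u,B,a,\xi,|\xi|^{-1}$ and $k$
stay bounded in $C^\infty$.
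\end{lemma}

\begin{proof}
Take $F_\pm=\delta\curl\bigl(i|\xi|^{-2}\xi\times a_\pm\,
e^{iS/\delta}\bigr)=(a_\pm+\delta a_\pm')e^{iS/\delta}$. Since
$(\p_t+Z_\mp\cdot\nabla)S=\mp\delta k$, we get
\[
 (\p_t+Z_\mp\cdot\nabla)F_\pm+\p Z_\pm F_\mp
 =(r_\pm+q_\pm\xi)e^{iS/\delta}+O(\delta)
\]
with smooth scalar functions $q_\pm$. The term
$q_\pm\xi e^{iS/\delta}$ differs by $O(\delta)$ from the gradient of
$-i\delta q_\pm e^{iS/\delta}$. It remains to apply $\bP$ and
Duhamel's formula.
\end{proof}

\subsection{The field-line system}
Let $\f_t$ be the flow of $u$ and $\psi_s$ the flow of the initial
field $B(0)$. The induction equation says that $\f_t$ carries $B(0)$
to $B(t)$. So the derivatives of $\f_t\circ\psi_s$ in $t$ and $s$ are
$u$ and $B$. Let $\chi_{t,s}$ be the lift of this map to the bundle of
unit covectors $\K=M\times\mathbb S^2$. For $\theta\in\K$ the {\bf
field-line system} is
\begin{equation}\label{line}
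 P(\p_t\mp\p_s)z_\pm+P\,\p Z_\pm z_\mp=0,\qquad z_\pm\perp n,
\end{equation}
with coefficients evaluated at $(x,n)=\chi_{t,s}\theta$. It is
hyperbolic with propagation speed $1$. Let $\Psi_t(\theta)$ be its
evolution operator in $L^2(\R,ds)$. Compactly supported solutions
depend continuously on $\theta$, so $\|\Psi_t(\theta)\|$ is lower
semicontinuous. Put
\[
 \Sigma=\{(x,n)\in\K: B(0,x)\cdot n=0\}.
\]
A field line is {\bf non-closed} if $s\mapsto\psi_s(x)$ is injective.
Let $\Sap$ be the closure of the part of $\Sigma$ that lies over
non-closed lines in $\inter M$. For a steady state both sets are
invariant, $\Psi$ is a cocycle, and we define
\begin{equation}\label{mufl}
 \mfl=\lim_{t\to\infty}\frac1t\log\sup_{\theta\in\Sigma}
 \|\Psi_t(\theta)\| .
\end{equation}

We call a closed field line in $\inter M$ {\bf regular} if the first
return map of a small transversal disc is the identity. The next
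statement is a version of the lower bound of \cite{FV95,VF98}.

\begin{proposition}\label{P:lower}
For $\theta\in\Sap$ one has $\|\bG_t\|_\cC\ge\|\Psi_t(\theta)\|$. If
$\theta\in\Sigma$ lies over a regular closed line of period $\ell$,
then $\chi_{0,\ell}\theta=\theta$, and the same bound holds with
\eqref{line} posed on $\R/\ell\Z$.
\end{proposition}

\begin{proof}
By semicontinuity we may assume in the first case that $\theta=(x,n)$
lies over a non-closed interior line. Let $z$ be a smooth solution of
\eqref{line} supported in $|s|<R$ up to time $t$. For a small
transversal disc $D\ni x$, the map $(s,y)\mapsto\psi_s(y)$ embeds
$[-R,R]\times D$ in $\inter M$. Put
\[
 S(t,\f_t\psi_sy)=n\cdot(y-x).
\]
Then $S$ is transported by $u$, and $B\cdot\nabla S=0$. Since
$n\perp B(0,x)$, we have $\nabla S(0,x)=n$. Let $z^y$ solve
\eqref{line} at the point of $\K$ given by $y$ and $\nabla S(0,y)$,
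with initial data $Pz(0,s)$. For $\beta\in C_c^\infty(D)$ the
amplitude $a(t,\f_t\psi_sy)=\beta(y)z^y(t,s)$ satisfies Lemma
\ref{L:wkb} with $k=0$ and $r=0$. As $\delta\to0$, the data $F(0)$
tend weakly to zero. Both flows preserve volume, so the volume element
has the form $j(y)\,ds\,dy$. Therefore
\[
 \int\beta^2\|z^y(t)\|^2j\,dy\le
 \|\bG_t\|_\cC^2\int\beta^2\|z^y(0)\|^2j\,dy .
\]
Concentrating $\beta$ at $x$ gives the claim.

Near a regular closed line the same $S$ is single-valued in a tube,
whence $\chi_{0,\ell}\theta=\theta$. The period $\ell(y)$ is smooth,
and we repeat the argument with the data $Pz(0,s\ell/\ell(y))$.
\end{proof}

\subsection{The weak-field cocycle}
Let now $u$ be a steady Euler flow, and let $\chi_t$ be the lift of
its flow to $\K$. System \eqref{weak} defines a cocycle
$\Phi^k_t(\theta)$ over $\chi_t$. Along an orbit we can choose a {\bf
parallel frame}, that is, an orthonormal basis of $n^\perp$ whose
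vectors satisfy $P\dot e=0$. In this frame $Q(t)$ is a real $2\times2$
matrix, and \eqref{weak} takes the form
\begin{equation}\label{dirac}
 \dot z_+=ikz_+-Qz_-,\qquad \dot z_-=-ikz_--Qz_+ .
\end{equation}
We fix $\Lambda>0$ such that, in operator norm, on all orbits
\begin{equation}\label{Lambda}
 |Q|\le\Lambda,\qquad|\dot Q|\le\Lambda^2 .
\end{equation}
For a nonempty compact invariant set $\cK\subset\K$ let
\begin{equation}\label{mustar}
 \Upsilon(t,\cK)=\sup_{\theta\in\cK,\ k\in\R}\|\Phi_t^k(\theta)\|,
 \qquad
 \mu_*(\cK)=\lim_{t\to\infty}\frac1t\log\Upsilon(t,\cK).
\end{equation}
We omit $\cK$ when $\cK=\K$. System \eqref{dirac} is trace-free, and
$\Upsilon$ is submultiplicative. So for $t\ge0$
\begin{equation}\label{submult}
 1\le e^{\mu_*(\cK)t}\le\Upsilon(t,\cK)\le e^{\Lambda t}.
\end{equation}

\begin{lemma}\label{L:attained}
If $\mu_*(\cK)>0$, then it is the top Lyapunov exponent of $\Phi^k$
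for some $k\in\R$ and some ergodic measure on $\cK$.
\end{lemma}

\begin{proof}
For large $|k|$ the variables
$\tilde z_\pm=z_\pm\mp(2ik)^{-1}Qz_\mp$ satisfy
$\dot{\tilde z}_\pm=\pm ik\tilde z_\pm+O(|\tilde z|/|k|)$. Thus
$\|\Phi^k_t\|\le Ce^{Ct/|k|}$, and $\mu_*(\cK)$ does not change if $k$
is restricted to a large compact interval $I$. The uniform growth rate
of a continuous cocycle over a flow on a compact metric space is the
top exponent of some ergodic measure \cite{Sch}. We apply this on
$\cK\times I$, where an ergodic measure is carried by one value
of~$k$.
\end{proof}

Part 1) of Theorem \ref{T:main} follows from \eqref{submult} and the
next proposition.

\begin{proposition}\label{P:weak}
In the setting of Theorem \ref{T:main},
$\liminf_{\e\to0}\|\bG^\e_t\|\ge\Upsilon(t)$.
\end{proposition}

\begin{proof}
Take $x\in\inter M$, a unit vector $n$ with $B_0(x)\cdot n\ne0$, and
$k\ne0$. Such triples are dense in $\K\times\R$. Choose
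$\xi_0\in\R n$ with $B_0(x)\cdot\xi_0=k$; note that \eqref{weak} is
even in $\xi$. Let $\f^\e_t$ be the flow of $u^\e$. Then
$B^\e=\e b^\e$, where $b^\e$ is the image of $B_0$ under $\f_t^\e$.
For $y$ near $x$ put $S(t,\f^\e_ty)=\xi_0\cdot(y-x)$, so that
$b^\e\cdot\nabla S=B_0(y)\cdot\xi_0$ along the trajectory of $y$.

Let $z^y$ solve \eqref{weak} along this trajectory, with $u^\e$ in
place of $u$, with frequency $B_0(y)\cdot\xi_0$, and with a fixed
initial value $z_0$. Apply Lemma \ref{L:wkb} with $\delta=\e$ and
$a(t,\f_t^\e y)=\beta(y)z^y(t)$, where $\beta$ is a cut-off near $x$.
The remainder is
\[
 r_\pm=\pm\e P\bigl[\p b^\e a_\mp-\der{b^\e}a_\pm\bigr]=O(\e).
\]
Letting $\e\to0$ and then concentrating $\beta$ at $x$, we obtain
$|\Phi^k_t(x,n)z_0|\le|z_0|\liminf\|\bG^\e_t\|$.
\end{proof}

\section{Essential spectral radius}\label{S:radius}

In this section $M=\T^3$. We show that the two amplitude systems
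account for all shortwave growth.

\begin{theorem}\label{T:norm}
For any smooth solution of \eqref{mhd}, steady or not,
\[
 \sup_{\theta\in\Sap}\|\Psi_t(\theta)\|\le\|\bG_t\|_\cC
 \le\sup_{\theta\in\Sigma}\|\Psi_t(\theta)\| .
\]
\end{theorem}

\begin{theorem}\label{T:limit}
In the setting of Theorem \ref{T:main},
\[
 \lim_{\e\to0}\|\bG_t^\e\|=\max\{\|\bG^0_t\|,\Upsilon(t)\}.
\]
\end{theorem}

Under the hypotheses of the second part of Theorem \ref{T:radius} we
have $\Sap=\Sigma$. Indeed, density of non-closed lines gives this
over $\{B\ne0\}$, and near a nondegenerate zero $B$ points in every
direction. So Theorem \ref{T:radius} follows from Theorem
\ref{T:norm}, \eqref{nuss} and \eqref{mufl}.

The lower bound in Theorem \ref{T:norm} is Proposition \ref{P:lower}.
For the upper bound we use operator algebras, as was done for a single
advecting field in \cite{SL}. Let $\fA$ be the norm closure of the
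classical pseudodifferential operators of order zero on
$L^2(\T^3;\C^6)$. It contains the ideal $\fK$ of compact operators,
and the principal symbol identifies $\fA/\fK$ with
$C(\K;\C^{6\times6})$ \cite{See}. Put
\[
 \bX=B(0)\cdot\nabla,\qquad \bW_sg=e^{s\bX}g=g\circ\psi_s .
\]
If $\bA\in\fA$ has symbol $a$, then $\bW_s\bA\bW_{-s}$ belongs to
$\fA$, is norm continuous in $s$, and has symbol $a\circ\chi_{0,s}$.
To a function $\bA\in L^1(\R;\fA)$ with symbols $a(s,\cdot)$ we attach
operators on $L^2(\T^3;\C^6)$ and $L^2(\R;\C^6)$:
\begin{align*}
 \bT(\bA)&=\int\bA(s)\bW_s\,ds,\\
 \bigl(\rho_\theta(\bA)z\bigr)(s')&=
 \int a(s,\chi_{0,s'}\theta)\,z(s'+s)\,ds .
\end{align*}
By the Riemann--Lebesgue lemma,
\begin{equation}\label{RL}
 \|\rho_\theta(\bA)(e^{iks}z)\|\to0\quad\text{as }|k|\to\infty .
\end{equation}
The upper bound is the combination of two propositions.

\begin{proposition}\label{P:repr}
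For each $t$ there is $\bA\in L^1(\R;\fA)$ such that
\[
 \max\{1,\|\bG_t\|\}=\|\Id+\bT(\bA)\|,\qquad
 \|\bG_t\|_\cC\le\|\Id+\bT(\bA)\|_\cC,
\]
and $\|\Psi_t(\theta)\|=\|\Id+\rho_\theta(\bA)\|$ for all
$\theta\in\K$.
\end{proposition}

\begin{proposition}\label{P:cross}
For every $\bA\in L^1(\R;\fA)$,
\[
 \|\Id+\bT(\bA)\|_\cC\le\sup_{\theta\in\Sigma}
 \|\Id+\rho_\theta(\bA)\| .
\]
\end{proposition}

\begin{proof}[Proof of Proposition \ref{P:repr}]
We extend \eqref{lin} to all of $L^2$ as
\begin{equation}\label{ext}
 (\p_t+Z_\mp\cdot\nabla)f_\pm=
 \bigl[[Z_\mp\cdot\nabla,\bP],\bP\bigr]f_\pm
 -\bP\,\p Z_\pm\bP f_\mp .
\end{equation}
The double commutator is the off-diagonal part of $Z_\mp\cdot\nabla$
with respect to $H\oplus H^\perp$. So the evolution operator of
\eqref{ext} is the direct sum of $\bG_t$ and a unitary operator. The
unitary substitution $g=f\circ\f_t$ gives
\begin{equation}\label{lagr}
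 (\p_t\mp\bX)g_\pm=\bD_\pm(t)g_\pm+\bC_\pm(t)g_\mp .
\end{equation}
Here $\bD_\pm,\bC_\pm$ are norm continuous families of
pseudodifferential operators of order zero, and $\bD_\pm$ are
skew-adjoint.

Let $\bU_t$ be the evolution operator of \eqref{lagr} with the
off-diagonal part $\bC$ removed. It is unitary. Its blocks are
products of $\bW_{\pm t}$ and blocks of a norm continuous family in
$\fA$, because after removal of $\bW_{\pm t}$ the equation is a linear
differential equation in $\fA$. The full evolution operator is $\bU_t$
times
\begin{equation}\label{dyson}
 \Id+\sum_{j\ge1}\ \int\limits_{0<t_1<\dots<t_j<t}
 \tilde\bC(t_j)\cdots\tilde\bC(t_1)\,dt_1\dots dt_j ,
\end{equation}
where $\tilde\bC(\tau)=\bU_\tau^{-1}\bC(\tau)\bU_\tau$. Move all the
shifts to the right. Since $\bC$ is off-diagonal, each nonzero block
of the integrand becomes an element of $\fA$ times $\bW_s$, with
\[
 s=\pm2(t_j-t_{j-1}+t_{j-2}-\cdots).
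\]
This element is continuous in $t_1,\dots,t_j$ and has norm at most
$C^j$. We use $s$ as a variable in place of $t_j$ and integrate over
the others. Then \eqref{dyson} becomes $\Id+\bT(\bA)$, with
$\|\bA\|_{L^1}\le2\sum(Ct)^j/j!$. This proves the claims about
$\bG_t$.

Now replace each element of $\fA$ by multiplication by its symbol at
$\chi_{0,s}\theta$, and $\bX$ by $\p_s$. This respects every operation
used above, and turns \eqref{dyson} into $\Id+\rho_\theta(\bA)$. It
turns \eqref{lagr} into
\[
 (\p_t\mp\p_s)z_\pm=\bigl[(\p_t\mp\p_s)P,P\bigr]z_\pm
 -P\,\p Z_\pm Pz_\mp .
\]
The components of $z_\pm$ along $n$ evolve isometrically, and those in
$n^\perp$ solve \eqref{line}. Hence
$\|\Id+\rho_\theta(\bA)\|=\max\{1,\|\Psi_t(\theta)\|\}$. Finally,
\eqref{RL} with $z_\pm\perp n$ shows that $\|\Psi_t(\theta)\|\ge1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:cross}]
Let $\fI\subset\fA$ be the ideal of operators whose symbols vanish on
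$\Sigma$. It is invariant under conjugation by $\bW_s$. We claim that
$\bT(\bA)$ is compact for $\bA\in L^1(\R;\fI)$. By density it suffices
to take $\bA(s)=h(s)\bA_0$, where $h\in C_c^\infty(\R)$ and the symbol
of $\bA_0$ is smooth and vanishes near $\Sigma$. Dividing this symbol
by $iB(0)\cdot\xi$, we write $\bA_0=\mathbf E\bX+\mathbf K$, with
$\mathbf E$ of order $-1$ and $\mathbf K$ compact. The operator
$\bX\int h\bW_s\,ds=-\int h'\bW_s\,ds$ is bounded, and the claim
follows.

We need two facts about the $C^*$-crossed product $\fA\rtimes\R$,
which is the universal completion of $L^1(\R;\fA)$. First, its
quotient by $\fI\rtimes\R$ is $(\fA/\fI)\rtimes\R$
\cite[Proposition 3.19]{Wil}. Second, since $\R$ is amenable, a
regular representation induced from a faithful representation of the
coefficient algebra is faithful \cite[Theorem 7.13]{Wil}.

By the claim and the first fact, $\bT$ induces a $*$-homomorphism from
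$C(\Sigma;\C^{6\times6})\rtimes\R$ to the Calkin algebra. By the
second fact, applied to the sum of all point evaluations,
$\bigoplus_{\theta\in\Sigma}\rho_\theta$ is faithful on this crossed
product. Its range does not contain $\Id$, by \eqref{RL}. So it
remains faithful, hence isometric, after a unit is adjoined. Since
$*$-homomorphisms do not increase norms, the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:limit}]
Let $\bX$ and $\bW_s$ correspond to $B_0$. The series \eqref{dyson}
for $\bG_t^\e$ is $\Id+\int\bA^\e(s)\bW_{\e s}\,ds$. By \eqref{comm},
the coefficients of \eqref{lagr} are built from multiplication
operators and from the conjugate of $\bP$ by $\f^\e_t$. They converge
in norm as $\e\to0$, because $\f_t^\e\circ\f_t^{-1}$ is the flow of an
admissible field that tends to zero in $C^1$. Also
$\bW_{\e s}\bA_0\bW_{-\e s}\to\bA_0$ for each $\bA_0\in\fA$. Hence
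$\bA^\e\to\bA^0$ in $L^1(\R;\fA)$.

Put $\hat\bA(k)=\int\bA^0(s)e^{iks}\,ds$. Then $\Id+\hat\bA(k)$ is the
series \eqref{dyson} for the state $(u,0)$, with $ik$ written in place
of $\bX$ in \eqref{lagr}. Passing to symbols, we find
\[
 \|\Id+\hat\bA(0)\|=\max\{1,\|\bG_t^0\|\},\qquad
 \sup_{k\in\R}\|\Id+\hat\bA(k)\|_\cC=\Upsilon(t).
\]
Since $\bW_{\e s}\to\Id$ strongly, the lower bound follows from the
first identity and Proposition \ref{P:weak}.

For the upper bound let $\e_j\to0$, and consider the $C^*$-algebra of
bounded sequences of operators modulo sequences tending to zero in
norm. In this algebra the constant sequences from $\fA$ commute with
the sequences $h(-i\e_j\bX)$, $h\in C_0(\R)$. We thus get a
$*$-homomorphism on $C_0(\R;\fA)$ which takes $\hat\bA$ to the
sequence $\int\bA^0(s)\bW_{\e_js}\,ds$. If $h(0)=0$, then
$h(-i\e_j\bX)\to0$ strongly. So the homomorphism vanishes on the ideal
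$C_0(\R\setminus\{0\};\fK)$. This ideal is the kernel of the map which
sends a function to the pair formed by its value at $0$ and its class
modulo $\fK$. Adjoining a unit, we obtain
\[
 \limsup_{j\to\infty}\|\bG_t^{\e_j}\|\le
 \max\Bigl\{\|\Id+\hat\bA(0)\|,\
 \sup_k\|\Id+\hat\bA(k)\|_\cC\Bigr\}.
\]
As $\Upsilon(t)\ge1$, this completes the proof.
\end{proof}

\section{General instability theorem}\label{S:general}

From now on $M$ is again the torus or a container, and $u$ is a steady
Euler flow with pressure $p$ and vorticity $\omega$.

\begin{theorem}\label{T:trace}
Let $\nu$ be an invariant probability measure on a compact invariant
set $\cK\subset\K$. If $m=\int\tr Q^2\,d\nu>0$, then
\[
 \mu_*(\cK)\ge\frac{m^2}{48\Lambda^3}.
\]
\end{theorem}

\begin{proof}
Fix $t>0$. By invariance of $\nu$ there is $\theta\in\cK$ along whose
orbit $\int_0^t\tr Q^2\,d\tau\ge mt$. We work with \eqref{dirac} on
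this orbit.

{\sc Step 1.} \emph{Passage to imaginary frequencies.}
The matrix $\Phi_t^k(\theta)$ is entire in $k$, and its norm is at
most $e^{(|\im k|+\Lambda)t}$. So $e^{-ikt}\Phi^k_t(\theta)$ is
bounded in the lower half-plane. By the Phragm\'en--Lindel\"of
principle,
\begin{equation}\label{PL}
 e^{-\kappa t}\|\Phi_t^{-i\kappa}(\theta)\|\le\Upsilon(t,\cK),
 \qquad\kappa>0 .
\end{equation}
We take $\kappa=6\Lambda^3/m$. Since $m\le2\Lambda^2$, we have
$\kappa\ge3\Lambda$.

{\sc Step 2.} \emph{The Riccati equation.}
For $k=-i\kappa$, the matrices $z_+=Y$, $z_-=-RY$ solve \eqref{dirac}
provided
\[
 \dot R=Q-2\kappa R-RQR,\qquad \dot Y=(\kappa+QR)Y .
\]
Let $Y(0)=\id$ and $R(0)=Q(0)/(2\kappa)$. The upper derivative of
$|R|$ is at most $\Lambda-2\kappa|R|+\Lambda|R|^2$, which is negative
when $|R|=\Lambda/\kappa$. Hence $R$ exists for all positive times,
and $|R|\le\Lambda/\kappa$. The difference $E=R-Q/(2\kappa)$ vanishes
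initially and solves
\[
 \dot E=-2\kappa E-RQR-\dot Q/(2\kappa).
\]
By \eqref{Lambda},
\[
 |E|\le\frac1{2\kappa}\Bigl(\frac{\Lambda^3}{\kappa^2}
 +\frac{\Lambda^2}{2\kappa}\Bigr)\le\frac{3\Lambda^2}{4\kappa^2}.
\]

{\sc Step 3.} \emph{Growth of the determinant.}
We have $|\tr(QE)|\le2\Lambda|E|$. Liouville's formula now gives
\begin{align*}
 \log|Y(t)|\ge\frac12\log\det Y(t)
 &=\kappa t+\frac12\int_0^t\tr(QR)\,d\tau\\
 &\ge\Bigl(\kappa+\frac m{4\kappa}
 -\frac{3\Lambda^3}{4\kappa^2}\Bigr)t
 =\Bigl(\kappa+\frac{m^2}{48\Lambda^3}\Bigr)t .
\end{align*}
Since $|R(0)|\le1$, we have $|Y(t)|\le2\|\Phi_t^{-i\kappa}(\theta)\|$.
Together with \eqref{PL} this yields
$2\Upsilon(t,\cK)\ge\exp\{m^2t/(48\Lambda^3)\}$.
\end{proof}

To find measures with $m>0$ we use the set
\[
 \K_0=\{(x,n)\in\K:\ u(x)\cdot n=\omega(x)\cdot n=0\}.
\]
It is compact, and it projects onto $M$ because the dimension is
three. It is invariant, since the flow preserves the fields $u$ and
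$\omega$. For $b\perp n$,
\begin{equation}\label{sym}
 (Q-Q^\top)b=P(\omega\times b)=(\omega\cdot n)\,n\times b .
\end{equation}
So on $\K_0$ the matrix $Q$ is symmetric, and $\tr Q^2>0$ unless
$Q=0$.

We call $x\in M$ a {\bf rigid point} if $Q$ vanishes on the whole
orbit of some $(x,n)\in\K_0$. The rigid points form a closed invariant
set.

\begin{corollary}\label{C:rigid}
Let $\cK\subset\K_0$ be compact and invariant, with $\mu_*(\cK)=0$. If
the projection of $\cK$ contains a nonempty open invariant set $O$,
then all points of $O$ are rigid.
\end{corollary}

\begin{proof}
Lift the normalized volume of $O$ to a probability measure on $\cK$. A
weak limit of its time averages is an invariant measure $\nu$ with the
same projection. By Theorem \ref{T:trace}, $\int\tr Q^2\,d\nu\le0$, so
$Q=0$ on the support of $\nu$. This support is compact and invariant,
and its projection contains $O$.
\end{proof}

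\section{Flows with zero exponent}\label{S:rigid}

In this section we finish the proof of Theorem \ref{T:main}. On the
torus we regard $u$ and $p$ as periodic functions on $\R^3$.

\subsection{Rigidity}

\begin{proposition}\label{P:rigid}
Suppose all points of $\inter M$ are rigid. Then the open set
$U=\{x\in\inter M:\nabla p(x)\ne0\}$ is invariant. Each of its
components has an axis, disjoint from it, about which
\begin{equation}\label{column}
 u=r\Omega\,e_\vartheta+Ve_z,\qquad\nabla p=r\Omega^2e_r ,
\end{equation}
where $\Omega\ne0$ and $V$ are locally functions of $r$. In
particular, $u$ is helical.
\end{proposition}

\begin{proof}
{\sc Step 1.} \emph{First integrals.}
Let $n$ be a covector given by rigidity at $x$. Since $u\perp n$, the
Euler equation yields $P\nabla p=-Qu=0$. Thus $\nabla p$ is parallel
to $n$, and $u\cdot\nabla p=0$. So $p$ is a first integral, and
$\xi=\nabla p$ solves the second equation in \eqref{BAS}. This shows
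that $U$ is invariant. On $U$ we may take $n=\nabla p/|\nabla p|$.
Since
\[
 \frac d{dt}\log|\xi|=-n\cdot\p u\,n=\tr Q=0,
\]
the function $|\nabla p|$ is a first integral too. Also $u\ne0$ on
$U$, because $\nabla p=-\p u\,u$.

{\sc Step 2.} \emph{Level surfaces are cylinders.}
The identity $Q=0$ says that $u$ is a parallel vector field on each
level surface of $p$ in $U$. So $|u|$ is locally constant on the
surface. The fields $e_1=u/|u|$ and $e_2=n\times e_1$ are parallel,
they commute, and the surface is flat. Its second fundamental form is
$h_{ij}=\nabla^2p(e_i,e_j)/|\nabla p|$. The equations of Gauss and
Codazzi read
\[
 h_{11}h_{22}=h_{12}^2,\qquad e_1h_{12}=e_2h_{11},\qquad
 e_1h_{22}=e_2h_{12}.
\]
Differentiating $u\cdot\nabla p=0$ along $u$ we find
$h_{11}=|\nabla p|/|u|^2>0$. Hence $e_1h_{11}=0$, and
$e_1e_1h_{12}=e_2e_1h_{11}=0$. So $h_{12}$ is an affine function of
time on each streamline. It is bounded there, as $|\nabla p|$ is
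constant, and therefore $e_1h_{12}=0$. The Gauss equation gives
$e_1h_{22}=0$, and then $e_2h_{11}=e_2h_{12}=0$.

Thus $h$ is locally a constant matrix of rank one. By Bonnet's theorem
the surface is locally a circular cylinder of radius $r=1/\tr h$. Its
axis passes through $x-rn$ in the direction of the kernel of $h$. A
parallel field on a cylinder has the form $r\Omega e_\vartheta+Ve_z$
with constant $\Omega$ and $V$. Here $\Omega\ne0$, since $h_{11}>0$.

{\sc Step 3.} \emph{The cylinders are coaxial.}
Near a point of $U$, the radius $r(q)$ and the axis
$\{o(q)+ze(q):z\in\R\}$, $|e|=1$, of the surface $\{p=q\}$ depend
smoothly on $q$. Let $\alpha$ be the component of $o'$ orthogonal to
$e$, and let $\beta=e'$. The distance from $x$ to the axis with
parameter $q=p(x)$ equals $r(p(x))$. Differentiating this identity we
get
\[
 |\nabla p|^{-1}=r'+(\alpha+z\beta)\cdot e_r .
\]
The left side is a first integral. Hence
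\[
 \Omega\,(\alpha+z\beta)\cdot e_\vartheta+V\beta\cdot e_r=0
\]
on an open set of $(\vartheta,z)$. The coefficient of $z$ gives
$\beta=0$, and then $\alpha=0$. So the axis is locally constant, and
\eqref{column} follows.

Streamlines in $U$ are circles or helices. On the other streamlines in
$\inter M$ one has $\ddot x=-\nabla p=0$.
\end{proof}

\subsection{Columnar flows}
We need the classical magnetorotational criterion in a form that
covers all wave vectors and allows axial flow. On a streamline of
\eqref{column} we use the rotating basis
$(e_1,e_2,e_3)=(e_r,e_\vartheta,e_z)$. In this basis the velocity
gradient is constant:
\begin{equation}\label{model}
 \p u=\Omega J+v\otimes e_1,\qquad Jb=e_3\times b,\qquad v_1=0 .
\end{equation}
Here $v=r\Omega'e_2+V'e_3$, so that $2\Omega v_2=r\,\p_r\Omega^2$.

\begin{lemma}\label{L:model}
Consider \eqref{weak} for a velocity gradient that has the constant
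form \eqref{model} in a basis rotating about $e_3$ at the rate
$\Omega$.
\begin{itemize}
\item[1)] If $\Omega v_2<0$, some solution with real $k$ grows
exponentially.
\item[2)] On a bounded set of parameters $(\Omega,v)$ with
$\Omega v_2\ge0$, solutions grow subexponentially, uniformly in the
parameters, in $n$ and in $k\in\R$.
\end{itemize}
\end{lemma}

\begin{proof}
Write $z_\pm=a\pm b$. In the rotating basis the equations are
\begin{gather*}
 \dot\xi=-(v\cdot\xi)e_1,\\
 P(\dot a+2\Omega Ja+a_1v)=ikb,\qquad P(\dot b-b_1v)=ika .
\end{gather*}
Suppose $n\perp v$ and $k\ne0$. Then $n$ is constant. Putting
$b=ik\eta$ we get $a=\dot\eta-\eta_1v$ and
\begin{equation}\label{eta}
 \ddot\eta+2\Omega n_3\,n\times\dot\eta
 +2\Omega v_2\,\eta_1Pe_1+k^2\eta=0 .
\end{equation}

For 1), take $n$ orthogonal to both $v$ and $e_1$. The characteristic
polynomial of \eqref{eta} is
\[
 (\lambda^2+k^2+2\Omega v_2)(\lambda^2+k^2)+4\Omega^2n_3^2\lambda^2 .
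\]
If $0<k^2<-2\Omega v_2$, it is negative at $\lambda=0$ and has a
positive root.

For 2), regard the system as a cocycle over a compact set of triples
$(\Omega,v,n)$. The proof of Lemma \ref{L:attained} applies to it
unchanged, so it suffices to consider ergodic measures. The quantity
$v\cdot\xi$ is constant, and if it is nonzero, then $n(t)\to\pm e_1$.
Hence every ergodic measure is carried by one fixed point, at which
$n\perp v$. For $k\ne0$ equation \eqref{eta} conserves the positive
definite form
\[
 |\dot\eta|^2+2\Omega v_2|\eta_1|^2+k^2|\eta|^2 .
\]
So all eigenvalues of the system for $(a,b)$ are imaginary. By
continuity the same is true for $k=0$.
\end{proof}

\subsection{The classification}

\begin{proof}[Proof of Theorem \ref{T:main}, parts 2) and 3)]
Let $\mu_*=0$. Corollary \ref{C:rigid} with $\cK=\K_0$ shows that
Proposition \ref{P:rigid} applies. By Lemma \ref{L:model} we have
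$\p_r\Omega^2\ge0$ on $U$. Follow a radial ray outward from a point of
$U$. As long as it stays in $U$, the quantity $|\nabla p|=r\Omega^2$
grows at least linearly. Therefore the ray can leave $U$ only through
$\p M$.

On the torus this contradicts the boundedness of $\nabla p$, unless
$U$ is empty. So $p$ is constant. In a container streamlines are
bounded. Hence $V=0$ in $U$, and $u=0$ in the rest of $\inter M$. The
components of $U$ are invariant under the flow, and so under rotation.
This is the form stated in 3).

Conversely, let $u$ be as in 3). The streamlines on which $u\ne0$,
together with the interior of $\{u=0\}$, fill a dense subset of $M$.
On each of them $\p u$ has the form \eqref{model}, with
$\Omega v_2\ge0$ and $|\Omega|,|v|\le2\|\p u\|_\infty$. Lemma
\ref{L:model} gives $\mu_*=0$.

Finally, let $p$ be constant on $\T^3$, and put $A=\p u(x)$. Then
$\f_t(x)=x+tu(x)$ and $u\circ\f_t=u$. Incompressibility gives
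$\det(\id+tA)=1$ for all $t$, so $A^3=0$. It follows that
\[
 \p u(\f_tx)=A(\id+tA)^{-1}=A-tA^2 .
\]
The left side is bounded, so $A^2=0$. In dimension three this means
that $A=v\otimes e_1$ for a unit vector $e_1$ and some $v\perp e_1$.
This is \eqref{model} with $\Omega=0$, and again $\mu_*=0$.
\end{proof}

\begin{corollary}\label{C:wall}
If no open piece of the wall of a container lies on a surface of
revolution, then $\mu_*>0$ for every nonzero steady flow in it.
\end{corollary}

\begin{proof}
Suppose $\mu_*=0$ and $u\not\equiv0$. Take the outward rays from a
small piece of a cylinder $\{r=r_0\}$ in a component of $U$. They stay
in this component until they reach $\p M$, say at
$r=\rho(\vartheta,z)$. The component is a domain of revolution, so
$\rho$ does not depend on $\vartheta$. By Sard's theorem one of the
rays meets $\p M$ transversally. Near that ray the graph of $\rho$ is
an open piece of $\p M$, a contradiction.
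\end{proof}

\section{Spectrum of field-aligned flows}\label{S:aligned}

In this section we prove Theorem \ref{T:aligned}. Let $B=cu$ with
$c\ne0$. Then $\chi_{t,s}=\chi_{t+cs}$, and the sets $\Sigma$ and
$\Sap$ do not depend on $c$. In a parallel frame along the orbit of
$\theta$, the field-line system is
\begin{equation}\label{al}
 (\p_t\mp\p_s)z_\pm+(1\pm c)\,Q(t+cs)\,z_\mp=0 .
\end{equation}
In the Lorentz coordinates $\tau=t+cs$, $\zeta=s+ct$ we have
$\p_t\mp\p_s=(1\mp c)(\p_\tau\mp\p_\zeta)$. Hence any solution
$w(\tau)$ of \eqref{weak}, with $k\in\C$, gives a solution of
\eqref{al}:
\begin{equation}\label{boost}
 z_\pm(t,s)=(1\pm c)\,w_\pm(t+cs)\,e^{ik(s+ct)} .
\end{equation}

\subsection{Super-Alfv\'en flows}

\begin{lemma}\label{L:boost}
If $\Sap$ is nonempty and $0<|c|<1$, then
\[
 \ress(\bG_t)\ge\exp\{(1-|c|)\,\mu_*(\Sap)\,t\}.
\]
\end{lemma}

\begin{proof}
Take $\theta\in\Sap$, $k\in\R$ and
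$w(\tau)=\Phi^k_\tau(\theta)w_0$ with $|w_0|=1$. Define $z$ by
\eqref{boost}, and let $I=\{s:|c|t\le cs\le|c|t+1\}$. By finite
propagation speed and Proposition \ref{P:lower},
\[
 \|z(t)\|_{L^2(I)}\le\|\bG_t\|_\cC\,\|z(0)\|_{L^2(I+[-t,t])}.
\]
The left side involves $w$ on the unit interval beginning at
$(1+|c|)t$, where $|w|$ varies by a factor at most $e^\Lambda$. The
right side involves $w$ on $[0,2|c|t+1]$. Taking the supremum over
$\theta$, $k$ and $w_0$, we obtain
\[
 \Upsilon\bigl((1+|c|)t,\Sap\bigr)\le C\sqrt{1+t}\;\|\bG_t\|_\cC
 \sup_{0\le\tau\le2|c|t+1}\Upsilon(\tau,\Sap),
\]
with $C$ independent of $t$. Now compare exponential rates and use
\eqref{nuss}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:aligned}, parts 1) and 2)]
Let $O$ be the set of non-rigid points of $\inter M$. It is open and
invariant, and by Proposition \ref{P:rigid} it is not empty.

{\sc Case 1: aperiodic.}
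Suppose the non-closed streamlines are dense in $O$, as they are in
part 2). The projection of the compact invariant set $\K_0\cap\Sap$
contains all such streamlines, hence it contains $O$. By Corollary
\ref{C:rigid}, $\mu_*(\Sap)>0$. Both parts follow from Lemma
\ref{L:boost}, with $\gamma=\mu_*(\Sap)/2$ and $c_0=1/2$.

{\sc Case 2: periodic.}
Otherwise some open subset of $O$ consists of periodic and stagnation
points. Interior points of $\{u=0\}$ are rigid, so we may assume that
$u\ne0$ on this subset. As in \cite{Shv}, we use that the prime period
is lower semicontinuous, and so has a point of continuity $x$. On a
small transversal disc through $x$ the period must equal the first
return time. Thus the streamline of $x$ is regular. Let $T$ be its
period.

Choose $\theta=(x,n)\in\K_0$. Its orbit is $T$-periodic by Proposition
\ref{P:lower}. Since $x$ is not rigid, $\tr Q^2$ has positive mean on
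this orbit. By Theorem \ref{T:trace} and Lemma \ref{L:attained}, there
is $k_0\in\R$ such that $\Phi_T^{k_0}(\theta)$ has an eigenvalue
outside the closed unit disc. The eigenvalues of an entire matrix
function are locally holomorphic away from a discrete set. After a
small real shift of $k_0$, we thus have an eigenvalue
$e^{T\lambda(k)}$ of $\Phi^k_T(\theta)$, with $\lambda$ holomorphic
near $k_0$ and $\re\lambda(k_0)=2\gamma>0$.

The corresponding solution is $w(\tau)=e^{\lambda(k)\tau}h(\tau)$ with
$T$-periodic $h$. Formula \eqref{boost} becomes
\[
 z_\pm=(1\pm c)\,h_\pm(t+cs)
 \exp\{(\lambda(k)+ick)t+(c\lambda(k)+ik)s\}.
\]
This function has the period $T/|c|$ of the field line if
\[
 k-ic\lambda(k)=2\pi cj/T,\qquad j\in\Z .
\]
Choose $j$ so that the right side is within $\pi|c|/T$ of $k_0$. By
Rouch\'e's theorem there is a root $k=k_0+O(c)$ for small $c$. The
norm of $z$ on the circle then grows exactly at the rate
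$\re(\lambda(k)+ick)$, which exceeds $\gamma$ for small $c$.
Proposition \ref{P:lower} and \eqref{nuss} give part 1).
\end{proof}

\subsection{Sub-Alfv\'en flows}

\begin{proof}[Proof of Theorem \ref{T:aligned}, part 3)]
If $|c|=1$, system \eqref{al} is triangular, and its solutions grow at
most linearly. Let $|c|>1$. Since $\omega=\alpha u$, we have
$\Sigma=\K_0$, and $Q$ is symmetric on $\Sigma$ by \eqref{sym}. The
numbers $1\pm c$ have opposite signs. So \eqref{al} conserves
\[
 \int\Bigl(\frac{|z_+|^2}{|1+c|}+\frac{|z_-|^2}{|1-c|}\Bigr)ds .
\]
In both cases $\mfl\le0$, and Theorem \ref{T:radius} applies.
\end{proof}

\subsection{Spectrum of the generator}

\begin{proof}[Proof of Theorem \ref{T:aligned}, part 4)]
Consider the operators $\bN=\bP\der{u}$ and $\bC=\bP\,\p u$ on $H$.
The first is skew-adjoint. The second is bounded and preserves the
admissible fields. By \eqref{comm} the commutator $[\bN,\bC]$ is
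bounded, so $\bC$ preserves the domain of $\bN$. For $\re\lambda\ne0$
put $\bR_\pm=(\lambda+(1\mp c)\bN)^{-1}$. Then
$\|\bR_\pm\|\le|\re\lambda|^{-1}$, and
\[
 \lambda-\bL=
 \begin{pmatrix}\bR_+^{-1}&0\\0&\bR_-^{-1}\end{pmatrix}
 \begin{pmatrix}\Id&(1+c)\bR_+\bC\\(1-c)\bR_-\bC&\Id\end{pmatrix}.
\]
The second factor is invertible whenever
$\Id-(1-c^2)\bR_+\bC\bR_-\bC$ is. Now multiply the identity
\[
 2c\lambda\bC=(1+c)\bR_+^{-1}\bC-(1-c)\bC\bR_-^{-1}-(1-c^2)[\bN,\bC]
\]
by $\bR_+$ on the left and by $\bR_-$ on the right. Since $c\ne0$, we
find that $\|\bR_+\bC\bR_-\|=O(|\lambda|^{-1})$ on any vertical line
other than the imaginary axis. So on such a line the resolvent of
$\bL$ exists and is uniformly bounded for large $|\im\lambda|$.

By the theorem of Gearhart and Pr\"uss \cite{Pr}, in a Hilbert space
$e^{t\lambda}\notin\sigma(\bG_t)$ if and only if the resolvent of
$\bL$ exists and is uniformly bounded on $\lambda+2\pi i\Z/t$. We have
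just shown that for $\re\lambda\ne0$ boundedness follows from
existence. This completes the proof.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BH} S.~A. Balbus and J.~F. Hawley, \emph{A powerful local
shear instability in weakly magnetized disks. I}, Astrophys. J.
\textbf{376} (1991), 214--222.

\bibitem{Borg} G.~Borg, \emph{Eine Umkehrung der Sturm-Liouvilleschen
Eigenwertaufgabe}, Acta Math. \textbf{78} (1946), 1--96.

\bibitem{Ch56} S.~Chandrasekhar, \emph{On the stability of the
simplest solution of the equations of hydromagnetics}, Proc. Nat.
Acad. Sci. USA \textbf{42} (1956), 273--276.

\bibitem{Ch60} S.~Chandrasekhar, \emph{The stability of
non-dissipative Couette flow in hydromagnetics}, Proc. Nat. Acad. Sci.
USA \textbf{46} (1960), 253--257.

\bibitem{FV91} S.~Friedlander and M.~M. Vishik, \emph{Instability
criteria for the flow of an inviscid incompressible fluid}, Phys. Rev.
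Lett. \textbf{66} (1991), 2204--2206.

\bibitem{FV95} S.~Friedlander and M.~M. Vishik, \emph{On stability and
instability criteria for magnetohydrodynamics}, Chaos \textbf{5}
(1995), 416--423.

\bibitem{GBHK} J.~P. Goedbloed, A.~J.~C. Beli\"en, B.~van der Holst
and R.~Keppens, \emph{Unstable continuous spectra of transonic
axisymmetric plasmas}, Phys. Plasmas \textbf{11} (2004), 28--54.

\bibitem{Ham} E.~Hameiri, \emph{On the essential spectrum of ideal
magnetohydrodynamics}, Comm. Pure Appl. Math. \textbf{38} (1985),
43--66.

\bibitem{HL} E.~Hameiri and P.~Laurence, \emph{The ballooning spectrum
of rotating plasmas}, J. Math. Phys. \textbf{25} (1984), 396--405.

\bibitem{Her} M.~R. Herman, \emph{Une m\'ethode pour minorer les
exposants de Lyapounov et quelques exemples montrant le caract\`ere
local d'un th\'eor\`eme d'Arnold et de Moser sur le tore de dimension
2}, Comment. Math. Helv. \textbf{58} (1983), 453--502.

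\bibitem{KPS} O.~N. Kirillov, D.~E. Pelinovsky and G.~Schneider,
\emph{Paradoxical transitions to instabilities in hydromagnetic
Couette-Taylor flows}, Phys. Rev. E \textbf{84} (2011), 065301(R).

\bibitem{KSF} O.~N. Kirillov, F.~Stefani and Y.~Fukumoto, \emph{Local
instabilities in magnetized rotational flows: a short-wavelength
approach}, J. Fluid Mech. \textbf{760} (2014), 591--633.

\bibitem{Kot} S.~Kotani, \emph{Ljapunov indices determine absolutely
continuous spectra of stationary random one-dimensional Schr\"odinger
operators}, Stochastic Analysis (Katata/Kyoto, 1982), North-Holland,
1984, 225--247.

\bibitem{LV} Y.~Latushkin and M.~Vishik, \emph{Linear stability in an
ideal incompressible fluid}, Comm. Math. Phys. \textbf{233} (2003),
439--461.

\bibitem{LZ} N.~R. Lebovitz and E.~Zweibel, \emph{Magnetoelliptic
instabilities}, Astrophys. J. \textbf{609} (2004), 301--312.

\bibitem{LH} A.~Lifschitz and E.~Hameiri, \emph{Local stability
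conditions in fluid dynamics}, Phys. Fluids A \textbf{3} (1991),
2644--2651.

\bibitem{LM} B.~C. Low and S.~W. McIntosh, \emph{The steady
incompressible ideal free-boundary flows of a hydromagnetic star},
arXiv:2607.05299.

\bibitem{Nus} R.~D. Nussbaum, \emph{The radius of the essential
spectrum}, Duke Math. J. \textbf{37} (1970), 473--478.

\bibitem{Pr} J.~Pr\"uss, \emph{On the spectrum of $C_0$-semigroups},
Trans. Amer. Math. Soc. \textbf{284} (1984), 847--857.

\bibitem{RMBM} A.~D. Rogava, S.~M. Mahajan, G.~Bodo and S.~Massaglia,
\emph{Swirling astrophysical flows -- efficient amplifiers of Alfv\'en
waves}, arXiv:astro-ph/0212132.

\bibitem{Sch} S.~J. Schreiber, \emph{On growth rates of subadditive
functions for semiflows}, J. Differential Equations \textbf{148}
(1998), 334--350.

\bibitem{Sec} P.~Secchi, \emph{On the equations of ideal
incompressible magneto-hydrodynamics}, Rend. Sem. Mat. Univ. Padova
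\textbf{90} (1993), 103--119.

\bibitem{See} R.~T. Seeley, \emph{Integro-differential operators on
vector bundles}, Trans. Amer. Math. Soc. \textbf{117} (1965),
167--204.

\bibitem{Shv} R.~Shvydkoy, \emph{The essential spectrum of advective
equations}, Comm. Math. Phys. \textbf{265} (2006), 507--545;
arXiv:math-ph/0412019.

\bibitem{Shv10} R.~Shvydkoy, \emph{Continuous spectrum of the 3D Euler
equation is a solid annulus}, arXiv:1010.4756.

\bibitem{SL} R.~Shvydkoy and Y.~Latushkin, \emph{Operator algebras and
the Fredholm spectrum of advective equations of linear hydrodynamics},
J. Funct. Anal. \textbf{257} (2009), 3309--3328.

\bibitem{Vel} E.~P. Velikhov, \emph{Stability of an ideally conducting
liquid flowing between cylinders rotating in a magnetic field}, Soviet
Phys. JETP \textbf{9} (1959), 995--998.

\bibitem{V96} M.~M. Vishik, \emph{Spectrum of small oscillations of an
ideal fluid and Lyapunov exponents}, J. Math. Pures Appl. \textbf{75}
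(1996), 531--557.

\bibitem{VF98} M.~Vishik and S.~Friedlander, \emph{Asymptotic methods
for magnetohydrodynamic instability}, Quart. Appl. Math. \textbf{56}
(1998), 377--398.

\bibitem{Wil} D.~P. Williams, \emph{Crossed Products of
$C^*$-Algebras}, Math. Surveys Monogr. 134, Amer. Math. Soc., 2007.

\end{thebibliography}

\end{document}
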